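\documentclass[12pt]{article}
\title{Root games on Grassmannians\\ and other cominuscule varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\too}{\rightsquigarrow}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\maketitle

\begin{abstract}
Purbhoo proved that his {\em root game} detects exactly the non-zero
Schubert intersection numbers on a Grassmannian, provided the board is
first enlarged by sufficiently many columns. He asked whether the
enlargement can be avoided. We prove that it can. We also show that the
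game is a necessary and sufficient test for non-vanishing on every
cominuscule flag variety except that of type $E_7$, and for the
Belkale--Kumar product on every partial flag variety of type $A$. The
winning plays come from compressing inversion graphs along transition
trees and, for the Cayley plane, from an estimate for the Casimir
operator. In simply laced types they imply transversality in every
characteristic.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Prior work}
\label{sec:prior}

The root game was introduced by Purbhoo \cite{P1} as a way to certify
that a Schubert intersection number is non-zero. This paper is about the
converse: when does a non-zero number guarantee that the game can be won?
We first set out the rules and what is known.

Let $G$ be a connected reductive complex group, with opposite Borel
subgroups $B,B_-$, maximal torus $T=B\cap B_-$, positive roots $\Phi^+$
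and Weyl group $W$. For $\pi\in W$, the Schubert variety
$X_\pi=\overline{B_-\pi B/B}$ has codimension $\ell(\pi)$, which is the
size of
$$\Inv(\pi)=\{\alpha\in\Phi^+\ |\ \pi\alpha\notin\Phi^+\}.$$
For $D\subset\Phi^+$, write $U_D$ for the sum of the root spaces indexed
by $D$. We order $\Phi^+$ in the usual way, so that a cover relation adds
a simple root. An {\bf ideal subset} is an upward closed subset of
$\Phi^+$.

The game for $\pi_1,\ldots,\pi_m\in W$ has one square for each positive
root. A position consists of a partition of the squares into
{\bf regions}, together with subsets $K_1,\ldots,K_m$ of $\Phi^+$. We say
that the squares in $K_k$ hold a {\bf $k$-token}. At the start there is
one region, and $K_k=\Inv(\pi_k)$.

For a root $\beta$, a {\bf $\beta$-string} of a set of roots $R$ is a
non-empty set of the form $R\cap(\alpha+\ZZ\beta)$. The
{\bf compression} $C^R_\beta D$ of a subset $D\subset R$ has the same
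number of elements as $D$ in each $\beta$-string of $R$, placed as far as
possible in the direction of $\beta$. The player has two operations.
\begin{itemize}
\item {\bf Splitting:} replace a region $R$ by $R\cap A$ and
$R\setminus A$, where $A$ is an ideal subset.
\item {\bf Moving:} choose a region $R$, a label $k$ and a
{\em positive} root $\beta$, and replace $K_k\cap R$ by
$C^R_\beta(K_k\cap R)$.
\end{itemize}
The player {\bf wins} on reaching a position in which every square holds
exactly one token.

For $GL(n)$, the root $x_i-x_j$ is drawn as the square in row $i$ and
column $j$. Tokens then travel up and to the right, ideal subsets are
closed in those two directions, and the move along $x_i-x_j$ is the move
$(i,j)$ of \cite{P2}. A move in \cite{P1} advances tokens by a single
step, and ours is that move repeated until nothing changes. The two agree
when $G$ is simply laced.

The game rests on a tangent space criterion.

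\begin{proposition}[\cite{P1}]
\label{prop:linalg}
Suppose $\sum\ell(\pi_k)=|\Phi^+|$. Then
$\int_{G/B}[X_{\pi_1}]\cdots[X_{\pi_m}]>0$ if and only if
$U_{\Phi^+}=\bigoplus_k b_kU_{\Inv(\pi_k)}$ for some
$b_1,\ldots,b_m\in B$.
\end{proposition}

\begin{theorem}[\cite{P1}]
\label{thm:win}
A win in the game for $\pi_1,\ldots,\pi_m$ implies that
$\int_{G/B}[X_{\pi_1}]\cdots[X_{\pi_m}]>0$.
\end{theorem}

The proof of Theorem~\ref{thm:win} is recalled in
Section~\ref{sec:geometry}. Its converse fails for some groups
\cite{P1}, and is not known for $GL(n)$. The strongest partial converse we
know of is the following one for Grassmannians.

Index the Schubert classes $[Y_\sigma]$ of $Gr_l(n)$ as in \cite{P2}, by
strings $\sigma$ with zeroes in positions $i_1<\cdots<i_{n-l}$ and ones
in positions $j_1<\cdots<j_l$. For $N\geq0$, define elements of $S_{n+N}$
by
\begin{align*}
\pi(\sigma,N)&=i_1\ldots i_{n-l}\;j_1\ldots j_l\;(n{+}1)\ldots(n{+}N),\\
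\pi'(\sigma,N)&=(i_1{+}N)\ldots(i_{n-l}{+}N)\;1\ldots N\;
  (j_1{+}N)\ldots(j_l{+}N),\\
\pi''(\sigma,N)&=i_{n-l}\ldots i_1\;(n{+}N)\ldots(n{+}1)\;j_l\ldots j_1.
\end{align*}
By \cite[Proposition 2.1]{P2}, for every $N\geq 0$ the intersection number
on $Fl(n{+}N)$ of
\begin{equation}
\label{eqn:padded}
\pi(\sigma_1,N),\ \ldots,\ \pi(\sigma_s,N),\
\pi'(\sigma_{s+1},N),\ \pi''(\sigma_{s+2},N)
\end{equation}
equals $\int_{Gr_l(n)}[Y_{\sigma_1}]\cdots[Y_{\sigma_{s+2}}]$.

\begin{theorem}[{\cite[Theorem 2]{P2}}]
\label{thm:old}
For $N\geq l$, the game for \eqref{eqn:padded} can be won if and only if
$\int_{Gr_l(n)}[Y_{\sigma_1}]\cdots[Y_{\sigma_{s+2}}]>0$.
\end{theorem}

Whether this holds for all $N$, and in particular for $N=0$, is posed as
an open problem in \cite[Section 4]{P2}. Our main result,
Theorem~\ref{thm:main}, shows that it does. The same theorem covers,
without any enlargement of the board, Lagrangian Grassmannians, maximal
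orthogonal Grassmannians, quadrics and the Cayley plane. It also covers
all Levi-movable problems on partial flag varieties of type $A$, and on
isotropic flag varieties whose flags include a maximal isotropic
subspace.

Non-vanishing on cominuscule varieties can already be decided in other
ways, such as the rule of Thomas and Yong \cite{TY} or the recursion of
Purbhoo and Sottile \cite{PS}. Pak and Robichaux \cite{PR} use
Proposition~\ref{prop:linalg} to decide Schubert vanishing in
probabilistic polynomial time. These results do not produce plays of the
game.

In type $A$, the combinatorial input to our proof is known. James and
Peel \cite{JP} reduced skew diagrams to Young diagrams by compressing
rows and columns. Liu \cite{Li} gave a Littlewood--Richardson rule of
this kind, and Billey and Pawlowski \cite{BP} realised the
Lascoux--Sch\"utzenberger transition tree by such operations. These
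operations need not go in the direction that the game permits. We show
how to reorient them, extend the idea of \cite{BP} to types $C$ and $D$,
and give a different argument for quadrics and the Cayley plane.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Associating a game to a Schubert problem on $G/P$}
\label{sec:associating}

Let $P\supset B$ be a parabolic subgroup. Its Levi subgroup $L\supset T$
has Lie algebra $\mathfrak l$, roots $\Phi_L$ and Weyl group $W_L$, with
longest element $w_P$. Schubert classes on $G/P$ are indexed by
$W^P=\{\pi\ |\ \Inv(\pi)\cap\Phi_L=\emptyset\}$, and we denote them by
$[X^P_\pi]$.

To $\pi_1,\ldots,\pi_m\in W^P$ we associate the game for
$\pi_1,\ldots,\pi_{m-1},\pi_mw_P$. The class $[X^P_\pi]$ pulls back to
$[X_\pi]$, and $[X_{\pi w_P}]$ pushes forward to $[X^P_\pi]$. Hence
\begin{equation}
\label{eqn:pullback}
\int_{G/B}[X_{\pi_1}]\cdots[X_{\pi_{m-1}}][X_{\pi_mw_P}]
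=\int_{G/P}[X^P_{\pi_1}]\cdots[X^P_{\pi_m}].
\end{equation}
Note also that
\begin{equation}
\label{eqn:last}
\Inv(\pi_mw_P)=(\Phi_L\cap\Phi^+)\sqcup w_P\Inv(\pi_m).
\end{equation}

\begin{definition}\rm
A {\bf block} is a congruence class of $\Phi^+\setminus\Phi_L$ modulo
$\ZZ\Phi_L$. A {\bf shape} in a block $\Lambda$ is a downward closed
subset of $\Lambda$. A list $\pi_1,\ldots,\pi_m\in W^P$ is
{\bf balanced} if $\sum_k|\Inv(\pi_k)\cap\Lambda|=|\Lambda|$ for every
block $\Lambda$.
\end{definition}

Each $U_\Lambda$ is an $L$-module, and the order on $\Lambda$ is generated
by adding simple roots of $L$. For $\pi\in W^P$ the set
$\Inv(\pi)\cap\Lambda$ is a shape, because $\pi$ keeps the positive roots
of $L$ positive. The element $w_P$ reverses the order on $\Lambda$, so
each shape $\lambda$ has a dual shape
$\lambda^\vee=\Lambda\setminus w_P\lambda$.

The sum of the coefficients of the simple roots outside $\Phi_L$ is
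constant on each block. We number the blocks
$\Lambda_1,\Lambda_2,\ldots$ so that this sum weakly decreases. Then each
$A_j=\Lambda_1\cup\cdots\cup\Lambda_j$ is an ideal subset.

The next proposition is a form of the known description of Levi-movable
problems \cite{BK,RR}; see \cite{KP} for type $A$. We include the proof.

\begin{proposition}
\label{prop:blocks}
Let $\pi_1,\ldots,\pi_m\in W^P$ be balanced. The number
\eqref{eqn:pullback} is positive if and only if, for every block
$\Lambda$ and general $g_1,\ldots,g_m\in L$,
\begin{equation}
\label{eqn:blocksum}
U_\Lambda=\bigoplus_k g_kU_{\Inv(\pi_k)\cap\Lambda}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eqn:pullback} applied to the list $\pi_1,\ldots,\pi_m,1$, our
number is the intersection number of $\pi_1,\ldots,\pi_m,w_P$ on $G/B$.
We apply Proposition~\ref{prop:linalg} to the latter list.

($\,\Longrightarrow\,$)
There are $b_k\in B$ for which the spaces $b_kU_{\Inv(\pi_k)}$ are
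independent. The subspaces $b_kU_{\Inv(\pi_k)\cap A_j}$ lie in the
$B$-module $U_{A_j}$ and their dimensions add up to $|A_j|$, so they span
it. On $U_{A_j}/U_{A_{j-1}}\cong U_{\Lambda_j}$, the element $b_k$ acts
through its image $g_k\in L$. Thus the spaces
$g_kU_{\Inv(\pi_k)\cap\Lambda_j}$ span $U_{\Lambda_j}$, and their sum is
direct by dimension. This is an open condition on $(g_1,\ldots,g_m)$.

($\,\Longleftarrow\,$)
If $\lambda$ is a shape then $U_\lambda$ is stable under $B_-\cap L$.
Since $(B\cap L)(B_-\cap L)$ is dense in $L$, we can satisfy
\eqref{eqn:blocksum} for all blocks at once with $g_k\in B\cap L$. Adding
the summand $U_{\Inv(w_P)}=U_{\Phi_L\cap\Phi^+}$ gives the condition of
Proposition~\ref{prop:linalg}.
\end{proof}

A list is {\bf Levi-movable} \cite{BK} if \eqref{eqn:blocksum} holds for
all blocks and general $g_k$. Equivalently, it is balanced and its
intersection number is positive. These are the intersection numbers that
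survive in the Belkale--Kumar product.

When $G$ is simple and there is just one block, $G/P$ is
{\bf cominuscule}. In that case ``balanced'' says only that the
codimensions add up to $\dim G/P$. Apart from one variety of type $E_7$,
the cominuscule varieties are the following.
$$
\begin{array}{clll}
 &[\mathfrak l,\mathfrak l]&U_\Lambda&G/P\\ \hline
\text{(A)}&\mathfrak{sl}_a\oplus\mathfrak{sl}_b\ (a,b\geq1)
  &\CC^a\otimes\CC^b&\text{Grassmannian}\\
\text{(C)}&\mathfrak{sl}_n\ (n\geq2)&\mathrm{Sym}^2\CC^n
  &\text{Lagrangian Grassmannian}\\
\text{(D)}&\mathfrak{sl}_n\ (n\geq4)&\bigwedge^2\CC^n
  &\text{maximal orthogonal Grassmannian}\\
\text{(Q)}&\mathfrak{so}_n\ (n\geq5)&\CC^n&\text{quadric}\\
\text{(E)}&\mathfrak{so}_{10}&\text{half-spin}&\text{Cayley plane}
\end{array}
$$

\begin{definition}\rm
A block $\Lambda$ of an arbitrary $G/P$ is {\bf standard} if the image of
$[\mathfrak l,\mathfrak l]$ in $\mathfrak{gl}(U_\Lambda)$, together with
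its action on $U_\Lambda$, is isomorphic to an entry of this table.
\end{definition}

All blocks of $G/P$ are standard in each of these cases:
\begin{enumerate}
\item[(i)] $G/P$ is cominuscule and not of type $E_7$;
\item[(ii)] $G=GL(n)$ and $P$ is arbitrary;
\item[(iii)] $G$ is symplectic or orthogonal, and the flags parametrised
by $G/P$ include a maximal isotropic subspace.
\end{enumerate}
In (ii) and (iii), $L$ is a product of general linear groups. Up to
duals, each $U_\Lambda$ is then the defining representation of one
factor, its symmetric or exterior square, or the tensor product of the
defining representations of two factors.

For a standard block we choose the isomorphism to respect Cartan and
Borel subalgebras. It identifies $\Lambda$, with its order, strings and
Weyl group action, with the block of a cominuscule variety $Y$. The
Schubert classes of $Y$ are indexed by shapes: $[Y_\lambda]$ is the class
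of the element $w_\lambda$ with $\Inv(w_\lambda)=\lambda$, and its
Poincar\'e dual is $[Y_{\lambda^\vee}]$ (see \cite{TY}). Write
$$[Y_\lambda][Y_\mu]=\sum_\nu c_{\lambda\mu}^\nu[Y_\nu].$$
These coefficients are non-negative, and vanish unless
$\lambda,\mu\subset\nu$. Applying Proposition~\ref{prop:blocks} first to
$G/P$ and then to $Y$ gives the following.

\begin{corollary}
\label{cor:blocks}
Suppose $\pi_1,\ldots,\pi_m$ is balanced and \eqref{eqn:pullback} is
positive. If $\Lambda$ is a standard block and
$\lambda_k=\Inv(\pi_k)\cap\Lambda$, then
$\int_Y[Y_{\lambda_1}]\cdots[Y_{\lambda_m}]>0$.
\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Non-vanishing for standard blocks}
\label{sec:main}

We can now state the main theorem.

\begin{theorem}
\label{thm:main}
Suppose that every block of $G/P$ is standard, and let
$\pi_1,\ldots,\pi_{s+2}\in W^P$ be balanced. Then the game for
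$\pi_1,\ldots,\pi_{s+1},\pi_{s+2}w_P$ can be won if and only if
$$\int_{G/P}[X^P_{\pi_1}]\cdots[X^P_{\pi_{s+2}}]>0.$$
In that case there is a winning play which begins by making each block a
region, and which moves only the labels $1,\ldots,s$.
\end{theorem}

\begin{corollary}
\label{cor:main}
\begin{enumerate}
\item[(a)] Theorem~\ref{thm:old} holds for every $N\geq0$, and only the
labels $1,\ldots,s$ need to be moved.
\item[(b)] On a cominuscule variety not of type $E_7$, a Schubert
intersection number is positive if and only if the associated game can be
won.
\item[(c)] In cases (ii) and (iii) above, a list is Levi-movable if and
only if the associated game can be won after each block has been made a
region.
\end{enumerate}
\end{corollary}

\begin{proof}
In (b), an unbalanced list has intersection number zero, and its game has
the wrong number of tokens. For a balanced list we use
Theorem~\ref{thm:main}.

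For (a), take $G=GL(n{+}N)$ and $L=GL(n{-}l)\times GL(l{+}N)$. Then
$\pi(\sigma,N)$ and $\pi'(\sigma,N)$ lie in $W^P$, and
$\pi''(\sigma,N)=\pi(\sigma,N)w_P$. So \eqref{eqn:padded} is the game
associated to a problem on the Grassmannian $G/P$, and (b) applies.

For (c), tokens never leave their regions, so a win of the stated kind
forces the list to be balanced. Now use Theorem~\ref{thm:main} and
Proposition~\ref{prop:blocks}.
\end{proof}

To prove the theorem we first ignore the rule that tokens must travel
upwards. Fix a block $\Lambda$, and write $C_\beta=C_\beta^\Lambda$ for
$\beta\in\Phi_L$.

\begin{definition}\rm
For $D,D'\subset\Lambda$, we write $D\too D'$ if $D'$ can be obtained from
$D$ by a finite sequence of elements of $W_L$ and compressions $C_\beta$,
where the roots $\beta\in\Phi_L$ may have either sign.
\end{definition}

\begin{proposition}
\label{prop:key}
If $\Lambda$ is standard and $c_{\lambda\mu}^\nu>0$, then
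$\nu\setminus\lambda\too\mu$.
\end{proposition}

This is proved in Sections~\ref{sec:graphs} and~\ref{sec:casimir}. The
next lemma shows that nothing was lost by ignoring directions.

\begin{lemma}
\label{lem:orient}
If $D\too\mu$ and $\mu$ is a shape, then $\mu$ can be obtained from $D$
using only compressions along negative roots of $L$.
\end{lemma}

\begin{proof}
For $w\in W_L$ and $\beta\in\Phi_L$ we have
\begin{equation}
\label{eqn:relations}
C_{w\beta}\,w=w\,C_\beta,\qquad C_{-\beta}=s_\beta\,C_\beta.
\end{equation}
The second identity holds because the reflection $s_\beta$ reverses each
$\beta$-string of $\Lambda$.

We claim that if $D\too D'$, then some translate $wD'$ can be reached
from $D$ by negative compressions. We use induction on the number of
steps. A further step by an element of $W_L$ only changes $w$. For a
further step $D''=C_\beta D'$, let $\gamma$ be the negative one of
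$\pm w\beta$. By \eqref{eqn:relations}, $C_\gamma wD'$ is either $wD''$ or
$s_\gamma wD''$. This proves the claim.

Thus we can reach $w\mu$ for some $w\in W_L$. If $w\neq1$, choose a
simple root $\beta$ of $L$ with $w^{-1}\beta$ negative. A shape is fixed
by every negative compression, so
$$C_{-\beta}\,w\mu=s_\beta\,w\,C_{w^{-1}\beta}\,\mu=s_\beta w\mu.$$
Since $\ell(s_\beta w)<\ell(w)$, repeating this step brings us to $\mu$.
\end{proof}

\begin{lemma}
\label{lem:play}
Let $\Lambda$ be standard and $c_{\lambda\mu}^\nu>0$. Suppose that $\nu$
is a region, and that the $k$-tokens in it occupy $\lambda$. Then they
can be moved so as to occupy $\nu\setminus\mu$.
\end{lemma}

\begin{proof}
Let $H$ be the set of squares of $\nu$ that hold no $k$-token, and let
$\beta$ be a positive root of $L$. The shape $\nu$ meets each
$\beta$-string of $\Lambda$ in an initial segment. A move along $\beta$
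pushes the $k$-tokens to the top of this segment, and so pushes $H$ to
the bottom of the string. In other words, it replaces $H$ by
$C_{-\beta}H$. Initially $H=\nu\setminus\lambda$. By
Proposition~\ref{prop:key} and Lemma~\ref{lem:orient}, we can reach
$H=\mu$.
\end{proof}

\begin{example}\rm
The running example of \cite{P2} has strings $1010101$, $1001011$ and
$0100111$, and is played there with $N=3$. With $N=0$ the permutations
are $2461357$, $2351467$ and $4317652$. We show the block, which consists
of rows $1,2,3$ and columns $4,\ldots,7$, and list the labels in each
square. After splitting off the $3$-tokens, three moves win the game:
$$
\begin{array}{|c|c|c|c|}\hline
12& & &3\\\hline 12&1& &3\\\hline 12&12&1& \\\hline
\end{array}
\ \xrightarrow{(4,6)}\
\begin{array}{|c|c|c|c|}\hline
2& &1&3\\\hline 2&1&1&3\\\hline 12&12&1& \\\hline
\end{array}
\ \xrightarrow{(4,7),\,(1,3)}\
\begin{array}{|c|c|c|c|}\hline
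2&1&1&3\\\hline 2&1&1&3\\\hline 2&2&1&1\\\hline
\end{array}
$$
\end{example}

As in \cite{P2}, we deal with longer lists by placing one label at a
time.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
($\,\Longrightarrow\,$)
Use Theorem~\ref{thm:win} and \eqref{eqn:pullback}.

($\,\Longleftarrow\,$)
Split along $A_1,A_2,\ldots$, so that each block becomes a region. By
\eqref{eqn:last}, each square of $\Phi_L\cap\Phi^+$ already holds exactly
one token. It remains to treat a single block $\Lambda$.

Put $\lambda_k=\Inv(\pi_k)\cap\Lambda$ and $\nu_1=\lambda_{s+2}^\vee$. By
\eqref{eqn:last}, the $(s{+}2)$-tokens in $\Lambda$ occupy
$\Lambda\setminus\nu_1$. By Corollary~\ref{cor:blocks}, the class
$[Y_{\nu_1}]$ occurs in $[Y_{\lambda_1}]\cdots[Y_{\lambda_{s+1}}]$. We can
therefore choose shapes $\nu_2,\ldots,\nu_{s+1}$ in turn so that
$$c_{\lambda_k\nu_{k+1}}^{\nu_k}>0\quad\text{and}\quad
[Y_{\nu_{k+1}}]\text{ occurs in }
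[Y_{\lambda_{k+1}}]\cdots[Y_{\lambda_{s+1}}].$$
Then $\nu_1\supset\cdots\supset\nu_{s+1}=\lambda_{s+1}$, and
$\lambda_j\subset\nu_k$ whenever $k\leq j\leq s+1$.

For $k=1,\ldots,s$ in turn, do the following. First split along the ideal
subset generated by $\Lambda\setminus\nu_k$. This makes $\nu_k$ a region,
containing the tokens of $\Lambda$ with labels $k,\ldots,s+1$, all in
their initial positions. Then use Lemma~\ref{lem:play} to move the
$k$-tokens onto $\nu_k\setminus\nu_{k+1}$.

At the end, the labels $s+2,1,2,\ldots,s,s+1$ occupy respectively
$$\Lambda\setminus\nu_1,\quad\nu_1\setminus\nu_2,\quad\ldots,\quad
\nu_s\setminus\nu_{s+1},\quad\nu_{s+1}.$$
These sets partition $\Lambda$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Compressing inversion graphs}
\label{sec:graphs}

In this section we prove Proposition~\ref{prop:key} in cases (A), (C) and
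(D). We may work in the cominuscule variety $Y$ itself. It is convenient
to embed its Weyl group in the group of infinite rank of the same type.

Our {\bf vertices} are the non-zero integers. An unordered pair $[p,q]$
of vertices is {\bf admissible} in type $A$ if $p$ and $q$ have opposite
signs, and in type $D$ if $p\neq q$. In type $C$ all pairs are
admissible, including loops $[p,p]$. A {\bf graph} is a set of admissible
pairs, called its edges. A {\bf relabelling} is a permutation of the
vertices, required to preserve signs in type $A$. It need not commute
with $p\mapsto-p$.

Let $p,q$ be distinct vertices, of the same sign in type $A$. We divide
the admissible pairs into ordered strings. These are $([p,h],[q,h])$ for
$h\neq p,q$, the string $([p,p],[p,q],[q,q])$ in type $C$, and singletons
for all remaining pairs. The compression $C_{p\to q}$ pushes the edges of
a graph to the far end of each string. It preserves inclusions between
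graphs, and preserves the number of edges.

Put $x_{-p}=-x_p$. The roots are the vectors $x_p+x_q$ with $[p,q]$
admissible and $p+q\neq0$. In this section we take such a root to be
positive when $p+q>0$. The Weyl group acts by permutations with
$w(-p)=-w(p)$, and $\Inv(w)$ is the graph
$$\Gamma(w)=\{[p,q]\text{ admissible}\ |\ p+q>0>w(p)+w(q)\}.$$

The block $\Lambda$ of $Y$ consists of all admissible pairs from a finite
set $I$. We have $I=\{-a,\ldots,-1\}\cup\{a+1,\ldots,a+b\}$ in type $A$,
and $I=\{1,\ldots,n\}$ in types $C$ and $D$. Its shapes are Young
diagrams in type $A$, and shifted Young diagrams otherwise. The group
$W_L$ consists of the relabellings of $I$, and $C_{x_q-x_p}=C_{p\to q}$
for $p,q\in I$.

Extra vertices give no extra freedom.

\begin{lemma}
\label{lem:isolated}
Let $D,D'\subset\Lambda$. If $D'$ is obtained from $D$ by compressions
and relabellings involving arbitrary vertices, then $D\too D'$.
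\end{lemma}

\begin{proof}
We show by induction that each intermediate graph $E$ is a relabelling of
some $E_0\subset\Lambda$ with $D\too E_0$. Consider a step $C_{p\to q}$.
If $p$ is isolated in $E$, the step does nothing. If $q$ is isolated, it
transposes $p$ and $q$. Otherwise $p$ and $q$ correspond to vertices in
$I$, and the step can be carried out on $E_0$. Finally, if two graphs on
$I$ are relabellings of each other, then they differ by a relabelling of
$I$.
\end{proof}

In view of this lemma, we use the symbol $\too$ for all graphs.

We need three facts about the Stanley symmetric functions $F_w$ of types
$A$, $C$ and $D$ \cite{S,BH,La}. Call $w$ {\bf Grassmannian} if the
sequence $w(1),w(2),\ldots$ has at most one descent (type $A$) or is
increasing (types $C$ and $D$). In that case $\Gamma(w)$ is, up to
relabelling, the diagram of a partition $\mu$. The partition is strict in
types $C$ and $D$. In type $A$ its parts are the degrees of the negative
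vertices.
\begin{enumerate}
\item[(F1)] For such $w$, the function $F_w$ is the Schur function
$s_\mu$ in type $A$, the Schur function $Q_\mu$ in type $C$, and the
Schur function $P_\mu$ in type $D$.
\item[(F2)] For two alphabets $\mathbf y,\mathbf z$, we have
$F_w(\mathbf y,\mathbf z)=\sum F_u(\mathbf y)F_v(\mathbf z)$, summed over
$w=uv$ with $\ell(w)=\ell(u)+\ell(v)$.
\item[(F3)] Suppose $w$ is not Grassmannian. Let $r\geq1$ be maximal with
$w(r)>w(r+1)$, and let $t>r$ be maximal with $w(t)<w(r)$. Write
$\tau_{ij}$ for the reflection in $x_j-x_i$, and put $v=w\tau_{rt}$ and
$$\Psi(w)=\{v\tau_{ir}\ |\ i<r,\ x_r-x_i\text{ is a root},\
\ell(v\tau_{ir})=\ell(w)\}.$$
Here $i$ may be negative in types $C$ and $D$. Then
$F_w=\sum_{w'\in\Psi(w)}F_{w'}$, and iterating this identity ends after
finitely many steps with a sum over Grassmannian elements.
\end{enumerate}
In type $A$, if $\Psi(w)$ is empty, (F3) is applied to
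$1\times w=1\,(w(1){+}1)\,(w(2){+}1)\ldots$ instead. This replacement
preserves $F_w$ and merely relabels $\Gamma(w)$. Fact (F3) is due to
Lascoux and Sch\"utzenberger \cite{LS} in type $A$, and to Billey
\cite{Bi} in types $C$ and $D$. See \cite{T1,T2} for accounts of all
three types.

For real functions $f,g$ on the vertices, define
$$\Gamma(f,g)=\{[p,q]\text{ admissible}\ |\ f(p)+f(q)>0>g(p)+g(q)\}.$$

\begin{lemma}
\label{lem:monotone}
Suppose $f(p)<f(q)$ and $g(p)<g(q)$, and let $g'$ be $g$ with its values
at $p$ and $q$ exchanged. Then
$C_{p\to q}\Gamma(f,g)\subset\Gamma(f,g')$.
\end{lemma}

\begin{proof}
The graph $\Gamma(f,g)$ is the intersection of the graph $E_f$ of pairs
with positive $f$-sum and the graph $E_g$ of pairs with negative $g$-sum.
Both sums increase along every string. So $E_f$ meets each string in a
final segment, and is fixed by $C_{p\to q}$. The graph $E_g$ meets each
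string in an initial segment, so $C_{p\to q}$ acts on it by transposing
$p$ and $q$. The result follows because $C_{p\to q}$ preserves
inclusions.
\end{proof}

The type $A$ case of the next lemma is contained in \cite{BP}.

\begin{lemma}
\label{lem:transition}
If $w'\in\Psi(w)$, then $\Gamma(w)\too\Gamma(w')$.
\end{lemma}

\begin{proof}
Use the notation of (F3), with $w'=v\tau_{ir}$. Put $b=w(t)=v(r)$ and
$c=w(r)=v(t)$. Then
\begin{equation}
\label{eqn:tail}
w(r+1)<\cdots<w(t)=b<c<w(t+1)<\cdots.
\end{equation}
Let $\Gamma^+=\Gamma(v)\cup\{[r,-r]\}$.

\paragraph{Claim (i)}
{\em Transposing the vertices $r$ and $t$, while fixing $-r$ and $-t$,
takes $\Gamma(w)$ to $\Gamma^+$.}
Edges avoiding $\pm r,\pm t$ are the same in $\Gamma(w)$ and $\Gamma(v)$.
Let $j\notin\{\pm r,\pm t\}$. For admissible pairs, \eqref{eqn:tail} gives
$$
\begin{array}{lclcl}
{}[r,-j]\in\Gamma(w)&\iff& j<r,\ w(j)>c&\iff&[t,-j]\in\Gamma(v),\\
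{}[t,-j]\in\Gamma(w)&\iff& j<r,\ w(j)>b&\iff&[r,-j]\in\Gamma(v),\\
{}[-r,j]\in\Gamma(w)&\iff& r<j<t&\iff&[-r,j]\in\Gamma(v),
\end{array}
$$
and $[-t,j]$ belongs to neither graph. Among the vertices $\pm r,\pm t$,
the only pairs with positive sum are $[r,r]$, $[r,t]$, $[t,t]$ and
$[-r,t]$. The first three are matched correctly, since $w(r)=v(t)$ and
$w(t)=v(r)$. The last lies in $\Gamma(w)$ but not in $\Gamma(v)$, and it
is sent to $[r,-r]$.

\paragraph{Claim (ii)}
{\em $\Gamma^+\too\Gamma(w')$.}
By Claim (i), $|\Gamma^+|=\ell(w)=|\Gamma(w')|$. So it is enough to
compress $\Gamma^+$ to a {\em subgraph} of $\Gamma(w')$. Also
$\ell(w')>\ell(v)$, which gives $v(i)<v(r)$.

Let $f(p)=p$ and $g(p)=v(p)$ for $p\neq r$, and let $f(r)=r+\frac13$ and
$g(r)=v(r)-\frac13$. This perturbation affects only a pair whose sums
were zero, so $\Gamma^+=\Gamma(f,g)$. Put $g'=g\circ\tau_{ir}$. Then $g'$
agrees with $w'$, except that $g'(i)=w'(i)-\frac13$. Hence $\Gamma(f,g')$
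and $\Gamma(w')$ have the same edges $[p,q]$ with $p+q\neq0$. A pair
$[p,-p]$ lies in $\Gamma(f,g')$ only if $|p|=r=|i|$.

Suppose $i\neq-r$. Then $\Gamma(f,g')=\Gamma(w')$, and the vertices
$i,r,-r,-i$ are distinct. We apply Lemma~\ref{lem:monotone} to $(i,r)$
and then to $(-r,-i)$, obtaining
$$C_{-r\to-i}\,C_{i\to r}\,\Gamma^+\subset\Gamma(w').$$
In type $A$ we have $i>0$, so both compressions are permitted.

Suppose $i=-r$. Then we are in type $C$, and $v(r)>0$. By
Lemma~\ref{lem:monotone},
$$C_{-r\to r}\,\Gamma^+\subset\Gamma(w')\cup\{[r,-r]\}.$$
The graph $\Gamma^+$ contains only the middle term of the string
$([-r,-r],[-r,r],[r,r])$. The compression moves this edge to $[r,r]$, so
$[r,-r]$ does not occur on the left hand side.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key} in cases (A), (C), (D)]
Let $u=w_\nu w_\lambda^{-1}$. Since
$\Inv(w_\lambda)\subset\Inv(w_\nu)$, we have
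$\ell(w_\nu)=\ell(u)+\ell(w_\lambda)$ and
$\Inv(u)=w_\lambda(\nu\setminus\lambda)$. So $\Gamma(u)$ is a relabelling
of $\nu\setminus\lambda$.

The right factors of $w_\nu$ are the elements $w_\kappa$ for shapes
$\kappa\subset\nu$. By (F1) and (F2), $F_u$ is therefore the skew
function $s_{\nu/\lambda}$, $Q_{\nu/\lambda}$ or $P_{\nu/\lambda}$,
according to the type. The classes of $Y$ multiply like the functions
$s_\lambda$, $Q_\lambda$ or $P_\lambda$ respectively \cite{Pr}. The
coefficient of $F_{w_\mu}$ in the skew function equals
$c_{\lambda\mu}^\nu$ in type $A$, and equals $c_{\lambda\mu}^\nu$ times a
power of $2$ in the other types \cite[I.5, III.5, III.8]{M}. In
particular it is non-zero.

The functions in (F1) are linearly independent. So iterating (F3) from
$u$ produces some Grassmannian element $z$ with partition $\mu$. By
Lemma~\ref{lem:transition}, $\Gamma(u)\too\Gamma(z)$, and $\Gamma(z)$ is a
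relabelling of $\mu$. Lemma~\ref{lem:isolated} completes the proof.
\end{proof}

\begin{example}\rm
In type $D$, take $\nu=(4,2)$ and $\lambda=(2,1)$. Then
$\nu\setminus\lambda$ is the path with edges $[1,5],[1,4],[2,4]$, and
$c_{\lambda\mu}^\nu>0$ for $\mu=(3)$ and $\mu=(2,1)$. The compression
$C_{4\to1}$ turns the path into a star, which is the shape $(3)$ up to
relabelling. The compression $C_{5\to2}$ turns it into a triangle, which
is the shape $(2,1)$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Quadrics and the Cayley plane}
\label{sec:casimir}

In case (Q) with $n$ odd, $\Lambda$ is a chain. Apply negative
compressions to $\nu\setminus\lambda$ until none of them has any effect.
The result is a shape of size $|\mu|$, and $\mu$ is the only such shape.

For the rest of this section we are in case (Q) with $n$ even, or in case
(E). Put $V=U_\Lambda$ and $\mathfrak l'=[\mathfrak l,\mathfrak l]$. We
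use the following properties. The algebra $\mathfrak l'$ is simply laced,
and we scale its roots to have squared length $2$. Both $V$ and
$\bigwedge^2V$ are irreducible. For each root $\beta$, every
$\beta$-string of $\Lambda$ has one or two elements. The number with two
elements is two in case (Q) and four in case (E).

Give $V$ a Hermitian inner product invariant under a compact form, and
choose a unit vector in each weight space. Choose root vectors $E_\beta$
so that $E_\beta$ and $E_{-\beta}$ are adjoint and belong to an
$\mathfrak{sl}_2$-triple. For $D\subset\Lambda$, let
$e_D\in\bigwedge^{|D|}V$ be the wedge product of the unit vectors indexed
by $D$, and let $\wt(D)$ be its weight for $\mathfrak l'$. Put
$$\Omega_\beta=E_\beta E_{-\beta}+E_{-\beta}E_\beta,\qquad
\Omega=\sum_{\beta>0}\Omega_\beta.$$
The first lemma is a special case of results of Kostant \cite{K}.

\begin{lemma}
\label{lem:scalar}
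The operator $\Omega$ acts as a scalar on each weight space of
$\bigwedge^dV$.
\end{lemma}

\begin{proof}
The Casimir element $Z$ of $\mathfrak l'$ differs from $\Omega$ by a
polynomial in the Cartan subalgebra. On $V^{\otimes d}$ it acts as
$\sum_{i<j}Z_{ij}-(d-2)\sum_iZ_i$, where the subscripts indicate the
factors on which it acts. Since $V$ and $\bigwedge^2V$ are irreducible,
each of these terms is a scalar on alternating tensors.
\end{proof}

Fix $D\subset\Lambda$. For a positive root $\beta$, consider the
two-element $\beta$-strings. Let $p=p_\beta$ count those in which $D$
contains only the lower element, and let $q=q_\beta$ count those in which
$D$ contains only the upper element. We call $\beta$ {\bf active} if
$pq>0$. We have $(\wt(D),\beta)=q-p$ and
$\wt(C_\beta D)=\wt(D)+p\beta$, so
\begin{equation}
\label{eqn:norm}
\|\wt(C_\beta D)\|^2=\|\wt(D)\|^2+2pq.
\end{equation}

One configuration will need separate treatment.

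\begin{lemma}
\label{lem:exception}
In case (E), suppose that $D$ has an active root, and that
$p_\beta=q_\beta=2$ for every active root $\beta$. Then $|D|=8$, and
$D\too\mu$ for every shape $\mu$ of size $8$.
\end{lemma}

\begin{proof}
Write the weights of $V$ as $\frac12\sum z_ix_i$, where
$z\in\{\pm1\}^5$ has an even number of entries $+1$. The positive roots
are $x_i\pm x_j$ for $i<j$. Translating $D$ by $W_L$, we may assume that
$x_1+x_2$ is active. Its four two-element strings are indexed by the four
possible values of $(z_3,z_4,z_5)$ when $z_1=z_2$. Any division of these
values into two pairs is given by the sign of one coordinate, say $z_3$.
So there is a sign $\epsilon$ such that, when $z_1=z_2$, we have $z\in D$
if and only if $z_1z_3=\epsilon$.

Let $\gamma$ be one of the four roots $x_3\pm x_4$, $x_3\pm x_5$. Its
two-element strings are indexed by $(z_1,z_2)$. Of the two with
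$z_1=z_2$, one contributes to $p_\gamma$ and the other to $q_\gamma$.
Hence $\gamma$ is active, and the same must be true of the two strings
with $z_1\neq z_2$. Any two weights with the same $(z_1,z_2)$ and
different $z_3$ form a string for one of these roots $\gamma$. So there
is a sign $\epsilon'$ such that, when $z_1\neq z_2$, we have $z\in D$ if
and only if $z_1z_3=\epsilon'$. Thus $D$ is $\{z_1z_3=\epsilon\}$ or
$\{z_2z_3=\epsilon\}$, and is a $W_L$-translate of $D_0=\{z_4=z_5\}$.

Now record a weight by the set of positions of its entries $+1$. There
are three shapes of size $8$. Each consists of
$\emptyset,45,35,34,25,24$ and two further weights: $23$ and $2345$ for
$\mu_1$, $23$ and $15$ for $\mu_2$, and $15$ and $14$ for $\mu_3$. We
compute
\begin{align*}
D_0&=\{\emptyset,12,13,23,45,1245,1345,2345\},\\
D_1=C_{-x_1-x_4}D_0&=\{\emptyset,12,13,23,45,25,35,2345\},\\
D_2=C_{-x_3-x_5}D_1&=\{\emptyset,12,13,23,45,25,35,24\}.
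\end{align*}
Then $C_{x_4-x_1}D_1=\mu_1$. The set $C_{x_4-x_1}D_2$ consists of
$\emptyset$ and all pairs except $13,14,15$, so it is a translate of
$\mu_2$. The set $C_{x_3-x_5}D_2$ consists of $\emptyset$ and all pairs
except $14,15,45$, so it is a translate of $\mu_3$.
\end{proof}

For a shape $\mu$, let $M_\mu\subset\bigwedge^{|\mu|}V$ be the
$L$-submodule generated by the lowest weight vector $e_\mu$.

\begin{lemma}
\label{lem:casimir}
Let $D\subset\Lambda$ be any subset of size $|\mu|$. If $e_D$ is not
orthogonal to $M_\mu$, then $D\too\mu$.
\end{lemma}

\begin{proof}
The hypothesis is unchanged if we translate $D$ by $W_L$. We use downward
induction on $\|\wt(D)\|$.

Suppose first that no root is active. Translate $D$ so that $\wt(D)$ is
antidominant. Then $q_\beta\leq p_\beta$, and so $q_\beta=0$, for every
$\beta>0$. Hence $e_D$ is killed by every $E_{-\beta}$, and is orthogonal
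to the image of every $E_\beta$. Since
$M_\mu=\CC e_\mu+\sum_{\beta>0}E_\beta M_\mu$, we get
$\langle e_D,e_\mu\rangle\neq0$. Thus $D=\mu$.

Now suppose that some root is active. If $e_{C_\beta D}$ is not
orthogonal to $M_\mu$ for some active $\beta$, we are done by
\eqref{eqn:norm} and induction. So assume that all these vectors are
orthogonal to $M_\mu$. The orthogonal projection onto $M_\mu$ commutes
with $\mathfrak l'$. Let $y\neq0$ be the projection of $e_D$.

We have $\|E_\beta e_D\|^2=p_\beta$ and $\|E_{-\beta}e_D\|^2=q_\beta$. By
Lemma~\ref{lem:scalar}, the eigenvalue of $\Omega$ on $e_D$ is therefore
$\sum(p_\beta+q_\beta)$, and so
\begin{equation}
\label{eqn:total}
\langle\Omega y,y\rangle=\sum_{\beta>0}(p_\beta+q_\beta)\,\|y\|^2.
\end{equation}

We also estimate the terms one at a time. In the irreducible
$\mathfrak{sl}_2$-module of highest weight $h$, the operator
$\Omega_\beta$ acts on the weight $q-p$ by the scalar
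$$\tfrac12\big(h(h+2)-(q-p)^2\big).$$
If $\beta$ is not active, then $e_D$ is an extreme vector with $h=p+q$,
and $\Omega_\beta y=(p+q)y$. If $\beta$ is active, then $E_\beta^{p}e_D$
is a multiple of $e_{C_\beta D}$, so $E_\beta^py=0$. In this case $y$
involves only highest weights $h\leq p+q-2$, and
$$\langle\Omega_\beta y,y\rangle\leq(2pq-p-q)\,\|y\|^2.$$
Comparing with \eqref{eqn:total}, we find that
\begin{equation}
\label{eqn:estimate}
\sum_{\beta\text{ active}}(p_\beta q_\beta-p_\beta-q_\beta)\geq0.
\end{equation}

For an active root we have $p,q\geq1$ and $p+q\leq4$. The corresponding
term is $0$ if $p=q=2$, and is $-1$ otherwise. So every active root has
$p=q=2$. This is impossible in case (Q). In case (E),
Lemma~\ref{lem:exception} gives $D\too\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key} in the remaining cases]
Apply Proposition~\ref{prop:blocks} to the shapes
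$\lambda,\mu,\nu^\vee$. Since $w_P\nu^\vee=\Lambda\setminus\nu$, we get
$$V=g_1U_\lambda\oplus g_2U_\mu\oplus g_3U_{\Lambda\setminus\nu}$$
for general $g_k\in L$. We may assume that $g_3^{-1}g_1=bb_-$, with
$b\in B\cap L$ and $b_-\in B_-\cap L$. Now $b_-$ preserves $U_\lambda$ and
$b$ preserves $U_{\Lambda\setminus\nu}$. Multiplying by $b^{-1}g_3^{-1}$
gives $V=U_\lambda\oplus gU_\mu\oplus U_{\Lambda\setminus\nu}$ for some
$g\in L$. This says that
$\langle ge_\mu,e_{\nu\setminus\lambda}\rangle\neq0$, so
Lemma~\ref{lem:casimir} applies to $D=\nu\setminus\lambda$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Remarks}
\label{sec:remarks}

The algorithm of \cite{P2} assigns a destination to each token in
advance. The extra columns ensure that every token starts to the left of
its destination. Our proof follows only the set of vacant squares, and
decides the direction of each move afterwards, in
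Lemma~\ref{lem:orient}. This is why it needs no extra room.

The last permutation plays a special role in Theorem~\ref{thm:main}. As in
\cite[Section 4]{P2}, symmetry is restored by appending the identity to
the list. For balanced $\pi_1,\ldots,\pi_m$ and standard blocks, the
intersection number is positive if and only if the game for
$\pi_1,\ldots,\pi_m,w_P$ can be won.

Several cases remain open. We have not proved
Proposition~\ref{prop:key} for the $27$-element block of type $E_7$.
There each root has six two-element strings, so the terms in
\eqref{eqn:estimate} can be positive and our argument stops. We have not
treated blocks of the form $\CC^a\otimes\CC^b$, $a\geq2$, with a
symplectic or orthogonal group acting on the second factor. Finally,
Theorem~\ref{thm:main} says nothing about unbalanced lists, in which
tokens must pass between blocks. In particular it does not settle the
converse of Theorem~\ref{thm:win} for $Fl(n)$.

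%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Geometric interpretation}
\label{sec:geometry}

We first recall from \cite{P1} why a win implies non-vanishing. Every
region has the form $R=A\setminus A'$ for ideal subsets $A'\subset A$. It
therefore gives a $B$-module $V_R=U_A/U_{A'}$, and we regard $U_D$ as a
subspace of $V_R$ for $D\subset R$. For a positive root $\beta$ with root
vector $E_\beta$, we have
\begin{equation}
\label{eqn:limit}
\lim_{\xi\to\infty}\exp(\xi E_\beta)\,U_D=U_{C^R_\beta D}.
\end{equation}
Indeed, the limit can be computed one string at a time, and it is stable
under $E_\beta$. On each string $E_\beta$ is a single Jordan block, whose
only stable subspaces are those spanned by final segments.

Call a position {\bf good} if, for every region $R$, there are
$b_k\in B$ with $V_R=\bigoplus_kb_kU_{K_k\cap R}$. This is an open
condition on the $b_k$, and on the subspaces. A winning position is good.
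If the position after a move is good, then by \eqref{eqn:limit} so is the
position before it. The same is true of a splitting, because general
$b_k$ give a direct sum decomposition of both the submodule and the
quotient. So if the game can be won, the initial position is good, and
Theorem~\ref{thm:win} follows from Proposition~\ref{prop:linalg}.

Combining \eqref{eqn:limit} with Lemma~\ref{lem:play} gives the following.

\begin{corollary}
\label{cor:curves}
Let $\Lambda$ be standard and $c_{\lambda\mu}^\nu>0$. Then, as subspaces of
$U_\Lambda/U_{\Lambda\setminus\nu}$, we can pass from $U_\lambda$ to
$U_{\nu\setminus\mu}$ by finitely many limits of the form
\eqref{eqn:limit}.
\end{corollary}

For Grassmannians, \cite[Theorem 3]{P2} shows for all $N$ that
$U_{\nu\setminus\mu}$ lies in the closure of the $B$-orbit of
$U_\lambda$. The sequence of limits is constructed there only for large
$N$. Corollary~\ref{cor:curves} shows that the three levels of
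specialisation in \cite[Section 5]{P2} are equivalent for every $N$.

Kleiman's transversality theorem can fail in positive characteristic. For
Schubert varieties in Grassmannians it is known to remain true
\cite{B,V}. A winning play does not depend on the field, and this gives
the same conclusion more generally.

\begin{theorem}
\label{thm:charp}
Suppose that $G$ is simply laced and that every block of $G/P$ is
standard. Let $\pi_1,\ldots,\pi_m\in W^P$ be balanced, with positive
intersection number. Over any algebraically closed field, general
translates of the Schubert varieties $X^P_{\pi_1},\ldots,X^P_{\pi_m}$ meet
transversally. In particular, this holds for the maximal orthogonal
Grassmannians and the Cayley plane in every characteristic.
\end{theorem}

\begin{proof}
We may take $G$ semisimple and simply connected. By
Theorem~\ref{thm:main}, the game for $\pi_1,\ldots,\pi_m,w_P$ can be won.
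Strings have at most two elements, and the structure constants between
root vectors of a Chevalley basis are $\pm1$. Hence \eqref{eqn:limit},
with the root subgroup in place of the exponential, holds over any field.
The argument above then gives $b_k\in B$ for which the spaces
$b_kU_{\Inv(\pi_k)}$ are independent.

The invariant form on the Chevalley lattice pairs opposite root vectors
to $\pm1$. In every characteristic it therefore identifies the cotangent
space of $G/P$ at the base point with $U_{\Phi^+\setminus\Phi_L}$, as a
$B$-module. The conormal space of $\pi_k^{-1}B_-\pi_kP/P$ becomes
$U_{\Inv(\pi_k)}$. So some translates of the Schubert cells meet
transversally at the base point.

Consider
$$\mathcal Z=\{(x,g_1,\ldots,g_m)\in G/P\times G^m\ |\
x\in g_kX^P_{\pi_k}\text{ for all }k\}.$$
This is a fibre bundle over $G/P$ with irreducible fibre, so it is
irreducible, and its dimension is $\dim G^m$. The points at which $x$
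lies in all the translated cells, and these meet transversally at $x$,
form an open subset. We have just shown that it is non-empty. Its
complement has dimension less than $\dim G^m$, and so misses the general
fibre of $\mathcal Z\to G^m$.
\end{proof}

\end{document}
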